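# A Simple Proof of the Goldberg–Seymour Conjecture on Edge-Colorings of Multigraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a multigraph with chromatic index $\chi'(G)$, maximum degree $\Delta(G)$, and density $\Gamma(G)$. Goldberg and Seymour conjectured that $\chi'(G)\le\max\{\Delta(G)+1,\lceil\Gamma(G)\rceil\}$, and Chen, Jing, and Zang proved this by a long analysis of extended Tashkinov trees. We give a short, self-contained proof. It replaces the trees by vertex sets on which part of a coloring is frozen, and it rests on two recoloring lemmas.

## 1. Introduction

All multigraphs in this paper are finite and loopless. The *chromatic index* $\chi'(G)$ of a multigraph $G=(V,E)$ is the least number of matchings that partition $E$. Computing it is NP-hard [10]. It is at least the maximum degree $\Delta(G)$, and it is at most $\frac32\Delta(G)$ by Shannon [16]. Vizing [19] and Gupta [9] bounded it by $\Delta(G)+\mu(G)$, where $\mu(G)$ is the largest edge multiplicity.

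A second lower bound comes from odd sets. Let $E(U)$ be the set of edges with both ends in $U$. When $|U|$ is odd, a matching has at most $(|U|-1)/2$ edges in $E(U)$. So $\chi'(G)$ is at least the *density*
$$\Gamma(G)=\max\left\{\frac{2|E(U)|}{|U|-1}:\ U\subseteq V,\ |U|\ge 3\text{ and odd}\right\},$$
taken to be $0$ if $|V|\le2$. Goldberg [7] and Seymour [15] conjectured that these two lower bounds nearly determine $\chi'(G)$, in the following sense.

**Theorem 1.1.** *For every multigraph $G$, we have $\chi'(G)\le\max\{\Delta(G)+1,\lceil\Gamma(G)\rceil\}$.*

Kahn [12] proved this asymptotically. Sharper approximations [4, 6, 14] came from the trees of Tashkinov [18], which generalize the paths of Kierstead [13]; see [17] for the history. Chen, Jing, and Zang [5] proved the full statement in a paper of 91 pages. Jing [11] then gave an algorithmic proof. Chen, Hao, Yu, and Zang [3] posted a shorter algorithmic argument along similar lines, in which Jing [11] reports an unresolved case.

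All three arguments grow an extended Tashkinov tree in nested layers and must show that this structure survives many Kempe changes. In [5] and [11] several statements are proved by a simultaneous induction on the layers. In [3] the trees are reduced along a lexicographic order with five parameters.

Our aim is a simpler proof of Theorem 1.1. We work with a *frame*, which consists of a vertex set, a set of edges whose colors are frozen, and a set of reserved colors. Its defining property concerns all colorings that respect the frozen data, and does not refer to how the set was built. The proof then has three steps.

- A vertex that can never miss a reserved color may be added to a frame (Lemma 3.2). This takes one argument along a path, and it replaces the case analysis on trees.
- A configuration called a *fork* cannot occur (Lemma 4.2).
- If a color leaves a closed frame at least three times, then we can add either the outer end of its last boundary edge or the alternating ears through all its other boundary edges (Section 5).

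We quote no earlier result, not even Tashkinov's theorem. Unlike [3] and [11], we do not obtain a polynomial-time algorithm.

Many ingredients are borrowed. The counting criterion in Lemma 2.2 goes back to Andersen [1] and Goldberg [8]. The proof of Lemma 3.2 adapts Kierstead's argument [13]. Chen and Jing [4] introduced the device of reserving two colors for each connecting color and renewing them as the set grows. They also showed that, under suitable conditions, one added vertex leads to a larger closed elementary set. Stable colorings, the interchangeability property in Lemma 4.4, the shift in (2.3), and the test on the last boundary edge are taken from [5]. Extension along ears was suggested by Asplund and McDonald [2] and carried out in [11] and [3]. The recoloring step in Lemma 4.2 comes from [3, Lemma 3.2], which parallels Jing's earlier lemmas on exit vertices [11]. Our contributions are the notions of frame and fork, the one-vertex form of Lemma 3.2, and the combination of the last-edge test with ears.

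Section 2 fixes the notation. Section 3 introduces frames and shows how they grow, Section 4 excludes forks, and Section 5 completes the proof.

## 2. Preliminaries

### 2.1. Terminology and Notation

From now on we fix a multigraph $G=(V,E)$, an integer $k\ge\Delta(G)+1$, and an edge $e$ with ends $x$ and $y$, such that $G-e$ is $k$-edge-colorable but $G$ is not. We shall prove the following.

**Theorem 2.1.** $\Gamma(G)>k$.

This implies Theorem 1.1. Indeed, let $H$ be a counterexample and let $k=\max\{\Delta(H)+1,\lceil\Gamma(H)\rceil\}$. Apply Theorem 2.1 to an edge-minimal spanning subgraph $G$ of $H$ that is not $k$-edge-colorable. We get $k<\Gamma(G)\le\Gamma(H)$, a contradiction.

For $X\subseteq V$, let $\partial(X)$ be the set of edges with exactly one end in $X$, and write $X+u$ for $X\cup\{u\}$. An edge or a path *meets* $X$ if it has a vertex in $X$. If $X$ is linearly ordered and $v\in X$, then $X^{\prec v}$ is the set of vertices preceding $v$.

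A *coloring* always means a proper edge-coloring of $G-e$ with colors from $\{1,\dots,k\}$. Under a coloring $\varphi$, a vertex $v$ *misses* a color if no edge at $v$ has that color. Let $\overline\varphi(v)$ be the set of colors missed by $v$, and let $\overline\varphi(X)=\bigcup_{v\in X}\overline\varphi(v)$. Our assumptions give:

**(2.1)** Every vertex misses a color. Each of $x$ and $y$ misses at least two colors, and they miss none in common.

For distinct colors $\alpha$ and $\beta$, consider the spanning subgraph formed by the edges of these two colors. An *$(\alpha,\beta)$-path* is a component of this subgraph that is a path, possibly a single vertex. A vertex $v$ missing $\alpha$ or $\beta$ is an end of such a path, denoted by $P_v(\alpha,\beta,\varphi)$. The *Kempe change* on an $(\alpha,\beta)$-path $P$ interchanges the two colors on $P$ and yields a coloring $\varphi/P$. It alters missing colors only at the ends of $P$.

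### 2.2. Elementary and Closed Sets

A set $X\subseteq V$ is *elementary* under $\varphi$ if no two of its vertices miss the same color. In that case $v_\alpha$ denotes the vertex of $X$ missing $\alpha$, for $\alpha\in\overline\varphi(X)$. A color is *closed* on $X$ if it does not appear on $\partial(X)$. The set $X$ is *closed* if all colors in $\overline\varphi(X)$ are closed on it.

**Lemma 2.2.** *Let $X$ be elementary and closed under $\varphi$, with $x,y\in X$. Then $|X|$ is odd, $|\overline\varphi(X)|\ge|X|+2$, and each color outside $\overline\varphi(X)$ appears an odd number of times on $\partial(X)$. If no color appears three or more times on $\partial(X)$, then $\Gamma(G)>k$.*

**Proof.** Each $\alpha\in\overline\varphi(X)$ forms a perfect matching of $X-\{v_\alpha\}$, so $|X|$ is odd. Every other color is present at all vertices of $X$, so it appears an odd number of times on $\partial(X)$. The bound on $|\overline\varphi(X)|$ follows from (2.1). Under the last hypothesis, every color appears on exactly $(|X|-1)/2$ edges of $E(X)$. Counting $e$ as well, we get $|E(X)|=k(|X|-1)/2+1$. ∎

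If $\alpha$ and $\beta$ are closed on $X$, then interchanging them on all edges of $G-X$ gives a coloring, denoted by $\varphi/(G-X,\alpha,\beta)$. For $\alpha=\beta$ this is $\varphi$.

### 2.3. Exit Paths and Ears

Let $P$ be a path with at least one edge, all of whose edges are colored $\alpha$ or $\beta$. We call $P$ an *$(\alpha,\beta)$-exit path* of $X$ if one end, the *exit*, is its only vertex in $X$, and the other end, the *tip*, misses $\alpha$ or $\beta$. We call $P$ an *$(\alpha,\beta)$-ear* of $X$ if it has at least two edges and its vertices in $X$ are exactly its two ends.

Let $X$ be elementary and let $\alpha\in\overline\varphi(X)$. An $(\alpha,\beta)$-path is *stray* if it does not contain $v_\alpha$. This term always refers to the first color named. Now let $\delta\notin\overline\varphi(X)$. Then $v_\alpha$ is the only vertex of $X$ missing $\alpha$ or $\delta$, which gives the first of the following observations.

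**(2.2)** The $(\alpha,\delta)$-path containing $v_\alpha$ includes exactly one exit path of $X$. A stray $(\alpha,\delta)$-path that meets $X$ includes two edge-disjoint exit paths with distinct tips.

**(2.3)** Let $P$ be an $(\alpha,\delta)$-exit path with exit $v$, let $\tau\in\overline\varphi(v)$, and suppose $\alpha$ and $\tau$ are closed on $X$. Then the edge $f$ of $P$ at $v$ has color $\delta$, and $P$ is an entire $(\tau,\delta)$-path under $\varphi'=\varphi/(G-X,\alpha,\tau)$. We say that $\varphi'/P$ arises by a *shift* along $P$. After the shift, $v$ misses $\delta$, the edge $f$ has color $\tau$, and every other edge meeting $X$ has its old color.

### 2.4. Stable Colorings

Let $X\subseteq V$ and $F\subseteq E-\{e\}$. A coloring $\pi$ is *$(X,F,\varphi)$-stable* if it agrees with $\varphi$ on $F$ and $\overline\pi(v)=\overline\varphi(v)$ for all $v\in X$. The class of stable colorings is unchanged when $\varphi$ is replaced by one of its members. It can only shrink when $X$ or $F$ is enlarged.

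**(2.4)** If $F$ contains every edge of color $\alpha$ that meets $X$, then the set of edges of color $\alpha$ meeting $X$ is the same under all stable colorings.

Indeed, each vertex of $X$ either keeps missing $\alpha$ or keeps its edge of color $\alpha$.

## 3. Frames

**Definition 3.1.** Let $\varphi$ be a coloring, and let $X\subseteq V$, $F\subseteq E-\{e\}$, and $R\subseteq\overline\varphi(X)$. We call the colors in $R$ *reserved*, and those in $D=\varphi(F)-\overline\varphi(X)$ *connecting*. The quadruple $(X,F,R,\varphi)$ is a *frame* if:

- **(F1)** $X$ is elementary under $\varphi$;
- **(F2)** $|R|\ge2|D|+2$; and
- **(F3)** for every $(X,F,\varphi)$-stable coloring, every $\rho\in R$, and every color $\beta\ne\rho$, no stray $(\rho,\beta)$-path has an edge in $F$, and, if $\beta\in\overline\varphi(X)$, no stray $(\rho,\beta)$-path meets $X$.

Once a frame is given, *stable* means $(X,F,\varphi)$-stable. A vertex $u\notin X$ is *safe* if there is no stable coloring under which $u$ misses a reserved color.

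The next three statements hold under every stable coloring and for every $\rho\in R$.

**(3.1)** A stray $(\rho,\beta)$-path has no edge in $F$ and no end in $X$. The same is true of any $(\alpha,\beta)$-path with $\alpha,\beta\notin\overline\varphi(X)\cup D$. So a Kempe change on either kind of path preserves stability.

**(3.2)** If $\beta\in\overline\varphi(X)-\{\rho\}$, then only one $(\rho,\beta)$-path meets $X$, and its ends are $v_\rho$ and $v_\beta$. Hence every $(\rho,\beta)$-path with an end outside $X$ is stray and avoids $X$.

**(3.3)** A safe vertex misses no color in $\overline\varphi(X)$.

The first two are immediate from the definition. For the third, suppose a safe vertex $u$ misses $\beta\in\overline\varphi(X)-R$. By (3.2) and (3.1), the Kempe change on the $(\rho,\beta)$-path from $u$ gives a stable coloring under which $u$ misses $\rho$, a contradiction.

Here is the first of our two recoloring lemmas.

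**Lemma 3.2.** *If $u$ is safe for a frame $(X,F,R,\varphi)$, then $(X+u,F,R,\varphi)$ is a frame.*

**Proof.** Write $K=\overline\varphi(X)$. Stability and the set $D$ refer to the given frame throughout. By (3.3), $X+u$ is elementary. Condition (F2) and the part of (F3) about $F$ are inherited. So if the lemma fails, then under some stable coloring $\pi_0$ a stray $(\rho,\beta)$-path $P$ meets $X+u$, where $\rho\in R$ and $\beta\in\overline\pi_0(X+u)$.

By (3.1), $P$ has no edge in $F$ and no end in $X$. Nor is $u$ an end, since otherwise $u$ would miss $\rho$ under $\pi_0$ or $\pi_0/P$. Thus $P$ has a subpath
$$(w,g_2,z_2,g_3,z_3,\dots,g_l,z_l),\qquad l\ge2,$$
in which $z_l$ is an end of $P$ and $w$ is the only vertex in $X+u$. Put $z_1=u$ and $X_i=X\cup\{z_1,\dots,z_i\}$, with $X_0=X$. These vertices and edges stay fixed while the coloring varies.

By (F2), we can choose pairwise disjoint two-element sets $R_\delta\subseteq R-\{\rho,\beta\}$ for $\delta\in D$. The set $R_0$ of the remaining reserved colors has at least two elements. For a stable coloring $\pi$, define
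$$S_0=K-\bigcup_{\delta\in D}R_\delta,\qquad S_i=S_{i-1}\cup\overline\pi(z_i)\cup\bigcup_{\delta\in D\cap\overline\pi(z_i)}R_\delta\quad(i\ge1).$$
Note that $S_i\subseteq\overline\pi(X_i)$. Call a stable coloring $\pi$ *$m$-bad* if $\pi(g_j)\in S_{j-1}$ for $2\le j\le m$ and $z_m$ misses a color in $\overline\pi(X_{m-1})$. Any such color is called *repeated*.

The coloring $\pi_0$ is $l$-bad. Let $m\ge1$ be least such that an $m$-bad coloring exists. By (3.3), $m\ge2$. By minimality, $X_{m-1}$ is elementary under every $m$-bad coloring $\pi$, and therefore

(1) for $1\le i<m$, the colors in $\overline\pi(z_i)$, and those in $R_\delta$ for $\delta\in D\cap\overline\pi(z_i)$, lie in $S_i-S_{i-1}$. In particular, they do not appear on $g_2,\dots,g_i$.

Call a color *free* if it lies in $R$ or outside $K\cup D$. The next statement allows us to change the repeated color.

(2) Let $\pi$ be $m$-bad with a repeated color $\alpha$, and let $\alpha'\in\overline\pi(X_{m-1})-\{\alpha\}$. Suppose that

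- (a) both $\alpha$ and $\alpha'$ are free, or one of them is reserved; and
- (b) $\{\alpha,\alpha'\}\subseteq S_{j-1}$ whenever $2\le j\le m$ and $\pi(g_j)\in\{\alpha,\alpha'\}$.

Then $Q=P_{z_m}(\alpha,\alpha',\pi)$ has no end in $X_{m-1}$, and $\pi/Q$ is $m$-bad, with repeated color $\alpha'$ and the same sets $S_0,\dots,S_{m-1}$.

To prove (2), let $a$ and $a'$ be the vertices of $X_{m-1}$ missing $\alpha$ and $\alpha'$. We claim that they lie on the same $(\alpha,\alpha')$-path. If both are in $X$, then one of the colors is reserved by (a), and (3.2) applies. Otherwise let $j$ be largest with $z_j\in\{a,a'\}$, and suppose $Q'=P_{z_j}(\alpha,\alpha',\pi)$ does not contain the other vertex. Then $\pi/Q'$ is stable by (a) and (3.1). This change alters no missing color in $X_{j-1}$. By (1) and (b), it alters none of $g_2,\dots,g_j$. It makes $a$ and $a'$ miss a common color, so $\pi/Q'$ is $j$-bad, contrary to the choice of $m$. The claim follows.

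Thus $Q$ contains neither $a$ nor $a'$, and so it has no end in $X_{m-1}$. The coloring $\pi/Q$ is stable by (a) and (3.1), and it is $m$-bad by (b). This proves (2).

We denote this change by $\alpha\to\alpha'$. When $\alpha=\alpha'$, it means that nothing is done.

(3) Some $m$-bad coloring has a free repeated color.

Indeed, if a repeated color $\alpha$ lies in $K-R$, apply $\alpha\to\alpha'$ with $\alpha'\in R_0$. Here (b) holds because both colors lie in $S_0$. If $\alpha\in D$, then it is missed by some $z_i$ with $i<m$. In that case apply $\alpha\to\alpha'$ with $\alpha'\in R_\alpha$, where (b) holds by (1).

Now choose an $m$-bad coloring $\pi$, a free repeated color $\alpha$, and an index $i$ with $1\le i\le m-1$, such that $\alpha$ does not appear on $g_2,\dots,g_i$ and $i$ is as large as possible. If $i<m-1$, then $\alpha=\pi(g_{i+1})\in S_i$. If $i=m-1$, then $\alpha$ appears on none of $g_2,\dots,g_m$, since $z_m$ misses it. In both cases (2) shows that

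(4) we may apply $\alpha\to\alpha'$ for any free $\alpha'\in S_i$ that does not appear on $g_2,\dots,g_{i+1}$.

We distinguish two cases.

**Case 1.** $g_{i+1}$ is incident with $z_i$.

Take $\tau\in\overline\pi(z_i)$. If $\tau\notin D$, then $\tau$ is free, and we apply $\alpha\to\tau$. If $\tau\in D$, we pick $\rho_1\in R_\tau$ different from $\pi(g_{i+1})$ and apply $\alpha\to\rho_1\to\tau$. These changes are allowed by (1), (2), and (4). Now both $z_i$ and $z_m$ miss $\tau$.

Suppose $i=m-1$. The color of $g_m$ lies in $S_{m-1}$ and is not missed by $z_{m-1}$, so it is missed by a vertex of $X_{m-2}$. Recolor $g_m$ with $\tau$. The result is stable, because $g_m$ neither lies in $F$ nor meets $X$. It is $(m-1)$-bad, because $z_{m-1}$ now misses the old color of $g_m$. This contradicts the choice of $m$.

So $i<m-1$. If $\tau\notin D$, then $\tau$ is a free repeated color that does not appear on $g_2,\dots,g_{i+1}$. If $\tau\in D$, pick $\rho_2\in R_\tau$ different from the current color of $g_{i+1}$ and apply $\tau\to\rho_2$. The path used avoids $z_i$ by (2), so $g_{i+1}$ keeps its color. By (1), $\rho_2$ is then a free repeated color that does not appear on $g_2,\dots,g_{i+1}$. Either outcome contradicts the choice of $i$.

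**Case 2.** $g_{i+1}$ is not incident with $z_i$; that is, $i=1$ and $w\in X$.

Pick distinct $\rho_1,\rho_2\in R_0$ with $\rho_1\ne\pi(g_2)$, and apply $\alpha\to\rho_1$ by (4).

Suppose $m\ge3$. By the choice of $i$, the edge $g_2$ must now have color $\rho_1$. Apply $\rho_1\to\rho_2$. The path used avoids $X$ by (3.2), so $g_2$ keeps its color. The repeated color $\rho_2$ now contradicts the choice of $i$.

So $m=2$. Let $\theta\in S_1$ be the color of $g_2$. If $\theta\notin K$, apply $\rho_1\to\theta\to\rho_2$, which is allowed since all three colors lie in $S_1$. The first change gives $g_2$ the color $\rho_1$, and the second does not affect $g_2$. Thus, whether or not $\theta\in K$, we reach a stable coloring under which $z_2$ misses a reserved color and $g_2$ has a color in $K$. The path from $z_2$ in these two colors contains $w\in X$, contradicting (3.2). ∎

A *seed* of a frame $(X,F,R,\varphi)$ is a possibly empty set $B$ of safe vertices, such that every edge of $F$ meets $X$ or has both ends in $B$. Fix linear orders on $X$ and $B$. A *closure* under a stable coloring $\pi$ is an ordered set $C$ built as follows. First list $X$, and then $B$. After that, as long as the set $A$ listed so far has an edge in $\partial(A)$ with color in $\overline\pi(A)-R$, append the outer end of such an edge. When the process stops, all colors in $\overline\pi(C)-R$ are closed on $C$.

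**Lemma 3.3.** *Let $C$ be a closure under a stable coloring $\pi$. Let $F'$ consist of $F$ and all edges meeting $C$ whose colors lie in $\overline\pi(C)-R$. Then $(C,F',R,\pi)$ is a frame. In particular, $C$ is elementary under $\pi$.*

**Proof.** We may assume $\pi=\varphi$. Add the vertices of $B$ one at a time by Lemma 3.2. Those not yet added remain safe, since the class of stable colorings only shrinks.

Next, in any frame $(A,F_A,R,\varphi)$ we may add to $F_A$ all edges meeting $A$ with colors in $\overline\varphi(A)-R$. This creates no connecting color. It also preserves (F3), because a stray $(\rho,\beta)$-path using a new edge would meet $A$ and have $\beta\in\overline\varphi(A)$.

After this enlargement, let $f\in\partial(A)$ have color $\beta\in\overline\varphi(A)-R$. Then $f$ has color $\beta$ under every stable coloring. If its outer end $u$ missed some $\rho\in R$ under such a coloring, the $(\rho,\beta)$-path from $u$ would meet $A$, contrary to (3.2). So $u$ is safe, and Lemma 3.2 lets us add it. Alternating these two operations produces $(C,F',R,\pi)$. ∎

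## 4. Forks and Interchangeability

**Definition 4.1.** Let $C$ be an ordered set, let $v\in C$, and let $N$ be a set of colors. Under a given coloring, an *$N$-fork before $v$* consists of a set $Z$ of edges with colors in $N$ and two distinct vertices $z_1,z_2\notin C$, each missing a color in $N$, such that
$$|Z\cap\partial(Y)|+|\{z_1,z_2\}\cap Y|\ge2\qquad\text{whenever }C^{\prec v}\subseteq Y\subseteq V.\tag{$*$}$$

We shall meet two kinds of forks. In both, all the colors that define the paths are assumed to lie in $N$.

**(4.1)** Two edge-disjoint exit paths of $C$, with exits in $C^{\prec v}$ and with distinct tips $z_1,z_2$, form an $N$-fork before $v$.

Indeed, each of the paths has an edge in $\partial(Y)$ or has its tip in $Y$.

**(4.2)** Let $O$ be an ear of $C$ with both ends in $C^{\prec v}$. Let $L$ be an $(\alpha,\beta)$-path that avoids $C$, has distinct ends $z_1,z_2$, and shares a vertex $w$ with $O$. Then $O$ and $L$ form an $N$-fork before $v$.

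To see this, split both $O$ and $L$ at $w$. If $w\notin Y$, then each part of $O$ has an edge in $\partial(Y)$. If $w\in Y$, then each part of $L$ has an edge in $\partial(Y)$ or has its end $z_i$ in $Y$.

Our second recoloring lemma says that no fork is attached before an exit.

**Lemma 4.2.** *Let $(X,F,R,\varphi)$ be a frame with a seed $B$, and let $\alpha\in\overline\varphi(X)-R$. Let $C$ be a closure under a stable coloring $\pi$, let $\delta\notin\overline\pi(C)$, and let $P$ be an $(\alpha,\delta)$-exit path of $C$ with exit $v\notin X$. Put $N=(\overline\pi(C^{\prec v})-R)\cup\{\delta\}$. Then there is no $N$-fork before $v$.*

**Proof.** Keep the frame, $B$, and $\alpha$ fixed, and choose a counterexample in which $A=C^{\prec v}$ is as large as possible. Let $(Z,z_1,z_2)$ be its fork, let $f$ be the edge of $P$ at $v$, and take $\tau\in\overline\pi(v)$. Since $C$ is elementary by Lemma 3.3, we have $\tau\notin N\cup R$. Both $\alpha$ and $\tau$ are closed on $C$.

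Shift along $P$ as in (2.3). Now $f$ is the only edge of $\partial(C)$ colored $\alpha$ or $\tau$, so it begins an $(\alpha,\tau)$-exit path $Q$ of $C$ with exit $v$. Interchange $\alpha$ and $\tau$ on all edges of $G-C$ that are not on $Q$, and call the resulting coloring $\sigma$. Then

(1) $\sigma$ agrees with $\pi$ on all edges meeting $C$ except $f$, and $\delta\in\overline\sigma(v)$.

(2) Under $\sigma$, each edge of $Z$ either has a color in $N$, or lies on $Q$ and has color $\tau$. Each $z_i$ either misses a color in $N$, or is the tip of $Q$ and misses $\tau$.

For edges meeting $C$, statement (2) follows from (1). For the rest, we follow the three interchanges. After the first, the edges of $Z$ in $G-C$ have colors in $(N-\{\alpha\})\cup\{\tau\}$, and each $z_i$ misses a color in this set. The second interchange, of $\tau$ and $\delta$ on $P$, keeps this true. The third turns $\tau$ into $\alpha$ everywhere in $G-C$ except on $Q$. So (2) holds.

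Every edge of $F$ meets $C$. Moreover $f\notin F$, since $f$ does not meet $X$ and has an end outside $B$. So $\sigma$ is stable by (1). Also by (1), the initial segment $A+v$ of $C$ extends to a closure $C'$ under $\sigma$. This set is elementary by Lemma 3.3. Since $N\subseteq\overline\sigma(A+v)-R$, we obtain:

(3) Under $\sigma$, every color in $N$ is closed on $C'$, and no vertex of $C'-C$ misses a color in $N$.

Apply $(*)$ with $Y=C'$. By (2) and (3), at most one $z_i$ lies in $C'$, and such a vertex misses $\tau$. If $\tau\in\overline\sigma(C')$, then $\tau$ is also closed on $C'$, so $Z\cap\partial(C')=\emptyset$, contradicting $(*)$. Hence $\tau\notin\overline\sigma(C')$, and neither $z_i$ lies in $C'$.

It follows that at least two edges of $Z$ lie in $\partial(C')$, and both are on $Q$. One of them is not $f$, so $Q$ has a vertex in $C'-C$. The tip of $Q$ is not in $C'$, because it lies outside $C$ and misses $\alpha$ or $\tau$. Therefore a final segment of $Q$ is an $(\alpha,\tau)$-exit path of $C'$ with exit $v'\in C'-C$.

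All of $A+v$ precedes $v'$ in $C'$. So the set $N'=(\overline\sigma((C')^{\prec v'})-R)\cup\{\tau\}$ contains $N\cup\{\tau\}$, and by (2) the triple $(Z,z_1,z_2)$ is an $N'$-fork before $v'$. This counterexample contradicts the choice of $A$. ∎

We now record what must be remembered from Lemma 4.2 as a frame grows.

**Definition 4.3.** Let $X$ be an ordered set that begins with $x,y$ and is elementary under $\varphi$, and suppose $1,2\in\overline\varphi(y)$. The triple $(X,F,\varphi)$ is *fork-free* if the following holds under every $(X,F,\varphi)$-stable coloring and for every $\delta\notin\overline\varphi(X)$: whenever a $(1,\delta)$-exit path of $X$ has exit $v\notin\{x,y\}$, there is no $\{1,2,\delta\}$-fork before $v$.

A frame $(X,F,R,\varphi)$ is *good* if $(X,F,\varphi)$ is fork-free and $1,2\notin R$. It is *complete* if it is good, $X$ is closed under $\varphi$, and every edge of $F$ meets $X$.

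A triple remains fork-free when $\varphi$ is replaced by a stable coloring or $F$ is enlarged.

**Lemma 4.4.** *Let $(X,F,\varphi)$ be fork-free, with every edge of $F$ meeting $X$. Let $\pi$ be stable, let $\alpha\in\overline\pi(X)$, and let $\beta\ne\alpha$. Suppose each color in $\{1,\alpha,\beta\}\cap\overline\pi(X)$ is closed on $X$ under $\pi$. Then no stray $(\alpha,\beta)$-path meets $X$ under $\pi$.*

**Proof.** If $\beta\in\overline\pi(X)$, then an $(\alpha,\beta)$-path meeting $X$ lies inside $X$. Its ends are therefore $v_\alpha$ and $v_\beta$, and it is not stray.

Suppose $\beta\notin\overline\pi(X)$ and a stray path meets $X$. By (2.2), there are three edge-disjoint $(\alpha,\beta)$-exit paths with distinct tips. Each begins with an edge of color $\beta$, so their exits are distinct. Under the stable coloring $\pi/(G-X,\alpha,1)$ they become $(1,\beta)$-exit paths. The last of their exits is a vertex $v\notin\{x,y\}$. By (4.1), the other two paths form a $\{1,2,\beta\}$-fork before $v$, a contradiction. ∎

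**Lemma 4.5.** *Let $(X,F,R,\varphi)$ be a good frame with a seed $B$. Suppose that $B\ne\emptyset$, or that some color in $\overline\varphi(X)-R$ is not closed on $X$. Then there is a complete frame $(T,F^*,R^*,\varphi)$ with $X\cup B\subseteq T$ and with no new connecting color.*

**Proof.** We use induction on $|V-X|$. Let $C$ be a closure under $\varphi$; by hypothesis, $C\ne X$. Let $(C,F',R,\varphi)$ be the frame given by Lemma 3.3. It has no new connecting color, and every edge of $F'$ meets $C$.

We first check that this frame is good. Let $\pi$ be $(C,F',\varphi)$-stable. Then $\pi$ is $(X,F,\varphi)$-stable, and by (2.4) the same ordered set $C$ is a closure under $\pi$. Suppose that, for some $\delta\notin\overline\varphi(C)$, there are a $(1,\delta)$-exit path of $C$ with exit $v\notin\{x,y\}$ and a $\{1,2,\delta\}$-fork before $v$. If $v\notin X$, this contradicts Lemma 4.2. If $v\in X$, then they are also an exit path and a fork for $X$, contradicting the goodness of the given frame.

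If $C$ is closed, we are done. Otherwise some $\rho\in R$ appears on $\partial(C)$. Take a color $\gamma$ missed by a vertex of $C-X$, so that $\gamma\notin R\cup\{1,2\}$. Under any $(C,F',\varphi)$-stable coloring, no stray $(\gamma,\beta)$-path meets $C$. This follows from Lemma 4.4 if $\beta\notin R$, and from (3.2) if $\beta\in R$. In particular, no such path has an edge in $F'$.

Hence $(C,F',R',\varphi)$ is a good frame, where $R'=(R-\{\rho\})\cup\{\gamma\}$. The empty set is a seed of it, and the color $\rho\in\overline\varphi(C)-R'$ is not closed on $C$. The induction hypothesis finishes the proof. ∎

## 5. Proof of Theorem 2.1

We first produce a complete frame, and then show that a largest one satisfies the last hypothesis of Lemma 2.2.

(1) For every coloring $\varphi$, with the colors named so that $1,2\in\overline\varphi(y)$, there is a complete frame with coloring $\varphi$ and no connecting color.

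Indeed, let $R$ consist of two colors missed by $x$. Then $(\{x\},\emptyset,R,\varphi)$ is a frame, since stray paths avoid $x$ by definition. The vertex $y$ is safe by (2.1), so $(\{x,y\},\emptyset,R,\varphi)$ is a frame by Lemma 3.2. It is good, because $1,2\notin R$ and the condition on forks is vacuous. Color $1$ is present at $x$ and missed by $y$, so it is not closed on $\{x,y\}$. Now Lemma 4.5, with $B=\emptyset$, gives (1).

Consider the complete frames $(T,F,R,\varphi)$ whose set $D$ of connecting colors satisfies
$$2|D|\le\max\{0,|T|-5\}.$$
By (1), such frames exist. Choose one with $|T|$ maximum. By Lemma 2.2, $|T|$ is odd, and we may assume that some color $\delta\notin\overline\varphi(T)$ appears at least three times on $\partial(T)$. We derive a contradiction.

(2) $|T|\ge5$, and hence $|T|\ge2|D|+5$.

Otherwise $T=\{x,y,z\}$. By (2.2), there is a $(1,\delta)$-exit path of $T$. Let $v$ be its exit, and let $\pi$ arise by a shift along it. One of $x,y$ differs from $v$. A color it misses under $\varphi$ appears on an edge joining the other one to $z$, and neither fact is affected by the shift. So any set that contains $x,y$ and is closed under $\pi$ contains $T$. It contains $T$ properly, because $v$ now misses $\delta$, which still appears on $\partial(T)$. Applying (1) to $\pi$ contradicts the maximality of $|T|$. This proves (2).

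Let $F_1\supseteq F$ be the set of all edges meeting $T$ with colors in $\overline\varphi(T)\cup D\cup\{\delta\}$, and let $R_1=\overline\varphi(T)-\{1,2\}$. The triple $(T,F_1,\varphi)$ is fork-free, so (2.4) and Lemma 4.4 give:

(3) Under every $(T,F_1,\varphi)$-stable coloring, $T$ is closed, $\delta$ appears on the same edges of $\partial(T)$, and no stray $(\alpha,\beta)$-path with $\alpha\in\overline\varphi(T)$ meets $T$.

By Lemma 2.2 and (2), we have $|R_1|\ge|T|>2(|D|+1)+2$. Hence $(T,F_1,R_1,\varphi)$ is a good frame.

(4) There is a good frame on $T$ that has a nonempty seed and whose connecting colors lie in $D\cup\{\delta\}$.

To prove this, let $v$ be the last vertex of $T$ incident with an edge of color $\delta$ in $\partial(T)$. Let $f$ be that edge and $u$ its outer end. There are at least three such vertices, so $v\notin\{x,y\}$. If $u$ is safe for $(T,F_1,R_1,\varphi)$, then $\{u\}$ is a seed and (4) holds.

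Otherwise $u$ misses some $\rho\in R_1$ under a stable coloring. Interchanging $\rho$ and $1$ outside $T$, we obtain a $(T,F_1,\varphi)$-stable coloring $\pi$ under which $u$ misses $1$. Then $f$ alone is a $(1,\delta)$-exit path of $T$. By (3) and (2.2), it is the only one. So every other edge of color $\delta$ in $\partial(T)$ lies on a $(1,\delta)$-ear, and both ends of each such ear precede $v$.

Let $B\ne\emptyset$ be the set of inner vertices of these ears, and let $F_2$ consist of $F_1$ and all their edges. We show that $(T,F_2,R_1,\pi)$ is a good frame with seed $B$. The key point is the following.

(5) Let $\sigma$ be $(T,F_2,\pi)$-stable, let $\rho\in R_1$, and let $\beta\in\{1,\delta\}$. Then no stray $(\rho,\beta)$-path contains a vertex of $B$.

Suppose such a path $L$ does. By (3), $L$ avoids $T$. Its ends are distinct, because every vertex of $B$ has an edge of color $\beta$. The coloring $\sigma'=\sigma/(G-T,\rho,2)$ is still $(T,F_2,\pi)$-stable, and under it $L$ is a $(2,\beta)$-path. By (4.2), $L$ and one of the ears form a $\{1,2,\delta\}$-fork before $v$.

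On the other hand, $T$ has a $(1,\delta)$-exit path under $\sigma'$ by (2.2). Its first edge must be $f$, since the other edges of color $\delta$ in $\partial(T)$ still lie on the frozen ears. So its exit is $v$. This contradicts the fork-freeness of $(T,F_1,\varphi)$ and proves (5).

Now consider a stray $(\rho,\beta)$-path, with $\rho\in R_1$, under a $(T,F_2,\pi)$-stable coloring. By (3), it avoids $T$ and hence $F_1$. The ear edges have colors $1$ and $\delta$, so it avoids them too by (5). Thus (F3) holds. The ears add no connecting color, so $(T,F_2,R_1,\pi)$ is a good frame.

If a vertex $z\in B$ missed some $\rho\in R_1$ under a stable coloring, then the $(\rho,1)$-path from $z$ would be stray by (3.2), contrary to (5). So all vertices of $B$ are safe. Every edge of $F_2$ meets $T$ or has both ends in $B$. Hence $B$ is a seed, and (4) is proved.

By (4) and Lemma 4.5, there is a complete frame on a set $T'\supsetneq T$ whose set $D'$ of connecting colors lies in $D\cup\{\delta\}$. Both $|T|$ and $|T'|$ are odd, so (2) gives
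$$2|D'|\le2|D|+2\le|T|-3\le|T'|-5.$$
This contradicts the maximality of $|T|$. Theorem 2.1 follows, and with it Theorem 1.1. ∎
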